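\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singular sets without ellipticity]{Singular sets of free boundaries and anisotropic minimal surfaces without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energy $\int\Phi(\na u)+\chi_{\{u>0\}}$ when $\Phi$ is only strictly convex with standard growth. No differentiability and no bound on $D^2\Phi$ is assumed. For almost every boundary datum in a one-parameter family, the free boundary of the largest minimizer is flat outside a set of dimension at most $n-2$. If $\Phi$ has a polynomial modulus of convexity, as for the orthotropic $p$-Laplacian, it is Lipschitz outside a closed set of finite $\Hm^{n-2}$ measure. The method also gives the Schoen--Simon--Almgren dimension bound for almost every level set of a Lipschitz function of least gradient, for every strictly convex norm, and a codimension-two bound for every Lipschitz minimizer of a strictly convex functional. All three results come from one second-order estimate that holds without strict convexity.
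\end{abstract}

\maketitle

\section{Introduction}

Given a convex function $\Phi$ and a bounded open set $D\subset\R^n$, $n\ge2$, consider nonnegative minimizers of
\[
\E^\Phi(u):=\int_D\Phi(\na u)+\chi_{\{u>0\}},
\]
and their free boundaries $\Gamma(u):=\partial\{u>0\}\cap D$. The problem goes back to \cite{AC,ACF}. For $\Phi(\xi)=|\xi|^2$, the monotonicity formula of Weiss \cite{W} reduces the study of singular points to cones, and the singular set has dimension at most $n-7$ \cite{O}.

No such formula is available for general $\Phi$. De Rosa, Neumayer and Yu \cite{DRNY} nevertheless proved that the singular set has dimension less than $n-2$ for the $p$-Laplacian, and whenever $\Lambda^{-1}\le D^2\Phi\le\Lambda$ and $\Phi$ is $C^{2,\alpha}$ on a suitable annulus. This is the counterpart of the theorem of Schoen, Simon and Almgren \cite{SSA}, which gives an $\Hm^{N-3}$-null singular set for hypersurfaces in $\R^N$ minimizing a smooth uniformly elliptic surface energy; see also \cite{DPM,DR}.

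These proofs rest on the stability inequality. The lower bound on the Hessian of the integrand makes the curvature term coercive, and the upper bound controls the cost of a cutoff. Natural models violate one bound or the other. The orthotropic integrand $\sum_i|\xi_i|^p$, left open in \cite[Section 7.4]{DRNY}, has a degenerate or unbounded Hessian at slopes that occur on the free boundary. The surface tension of a crystal with a facet is not even differentiable. For general norms one has density estimates and planar results \cite{ANP}, but we know of no bound on the singular set comparable to \cite{SSA}.

We show that, for almost every datum, these dimension bounds are consequences of strict convexity alone. Our assumptions are:
\begin{enumerate}
\item[(H1)] $\Phi\colon\R^n\to[0,\infty)$ is strictly convex and $\Phi(0)=0$;
\item[(H2)] $\Lambda^{-1}|\xi|^p-\Lambda\le\Phi(\xi)\le\Lambda(|\xi|^p+1)$ for some $p>1$ and $\Lambda\ge1$.
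\end{enumerate}
We call a convex function $G$ \emph{polynomially convex} if for each $R$ there are $c>0$ and $q\ge2$ with
\begin{equation}\label{eq:poly}
G(\xi')\ge G(\xi)+\zeta\cdot(\xi'-\xi)+c|\xi'-\xi|^q\qquad\text{for }\xi,\xi'\in B_R,\ \zeta\in\partial G(\xi).
\end{equation}
Examples are $\sum_i|\xi_i|^p$ for every $1<p<\infty$, and the sum of $|\xi|^2$ and an arbitrary norm.

Let $D$ be convex and let $g\ge0$ satisfy the \emph{bounded slope condition}: at each point of $\partial D$, $g$ is touched from above and from below on $\partial D$ by affine functions of uniformly bounded slope. This holds for $C^2$ data on a uniformly convex $C^2$ domain. For $\tau>0$, let $u_\tau$ be the largest minimizer of $\E^\Phi$ with boundary values $g+\tau$. It exists and is Lipschitz; see Section~\ref{sec:lift}.

The \emph{half-plane solutions} are $h_e(x)=\alpha(e)(x\cdot e)_+$, where $|e|=1$ and $\alpha(e)$ is the unique minimum point of $(\Phi(te)+1)/t$ on $(0,\infty)$. A point $z\in\Gamma(u)$ is \emph{flat} if every limit of $u(z+r\,\cdot)/r$ as $r\to0$ is a half-plane solution. We write $\Sing(u)$ for the closed set of free boundary points near which $\{u>0\}$ is not the epigraph of a Lipschitz function.

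\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. For almost every $\tau>0$ the following hold.
\begin{enumerate}
\item[(a)] All points of $\Gamma(u_\tau)$ are flat, outside a set of Hausdorff dimension at most $n-2$.
\item[(b)] If $\Phi$ is polynomially convex, then
\[
\Hm^{n-2}(\Sing(u_\tau))<\infty.
\]
Moreover, $\na u_\tau|_{\{u_\tau>0\}}$ has a nonzero essential limit at every point of $\Gamma(u_\tau)$ outside a set of $\sigma$-finite $\Hm^{n-2}$ measure.
\end{enumerate}
\end{theorem}

For surface energies, let $\Psi\colon\R^N\to[0,\infty)$, $N\ge3$, be convex, positively one-homogeneous and positive away from the origin. Let $W=\partial\Psi(0)$ be its Wulff shape. A set $E$ satisfies the \emph{Wulff condition of radius $s$} at $y$ if there is $\zeta\in\partial W$ such that, up to null sets,
\[
y-s(W-\zeta)\subset E\qquad\text{and}\qquad y+s(W-\zeta)\subset E^c .
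\]
For the area functional this is the two-sided ball condition.

\begin{theorem}\label{thm:per}
Let $w$ be a Lipschitz local minimizer of $\int\Psi(\na w)+Hw$ in an open set $\Omega\subset\R^N$, with $H\in L^\infty(\Omega)$. Put $E_\tau=\{w>\tau\}$ and $M_\tau=\operatorname{spt}|D\chi_{E_\tau}|$.
\begin{enumerate}
\item[(a)] For $K\Subset\Omega$ and small $s>0$ there is a Borel set $\mathcal B_s$ such that
\[
\int_\R\Hm^{N-1}(\{w=\tau\}\cap\mathcal B_s)\,d\tau\le Cs^2,
\]
and, for almost every $\tau$, the set $E_\tau$ satisfies the Wulff condition of radius $s$ at every point of $M_\tau\cap K\setminus\mathcal B_s$. The constant $C$ depends only on $K$, $\Omega$, $\|H\|_\infty$ and the Lipschitz constants of $w$ and $\Psi$.
\item[(b)] If $\{\Psi\le1\}$ is strictly convex, then for almost every $\tau$ all blow-ups of $E_\tau$ are half-spaces at every point of $M_\tau$ outside a set of dimension at most $N-3$.
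\end{enumerate}
\end{theorem}

With $H=0$ this applies to the Plateau problem, through Lipschitz functions of least gradient. Another example is the minimizer of $\int\Psi(\na w)+\frac12(w-f)^2$ on a flat torus with $f$ Lipschitz. It is Lipschitz by comparison with its translates, and its level sets are the equilibrium crystals with potential $-f$; see \cite{C}.

Without a free boundary, no data need to be excluded.

\begin{theorem}\label{thm:scalar}
Let $F\colon\R^N\to\R$, $N\ge2$, be strictly convex, and let $w$ be a Lipschitz local minimizer of $\int F(\na w)$. Outside a set of dimension at most $N-2$, all blow-ups of $w$ are linear. If $F$ is polynomially convex, then $\na w$ is essentially continuous at every point outside a set of $\sigma$-finite $\Hm^{N-2}$ measure.
\end{theorem}

Such minimizers need not be $C^1$ when $N\ge4$ \cite{M}. For planar results see \cite{DS,LT}.

\begin{remark}
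The exponent in Theorem~\ref{thm:per}(a) is sharp. Let $\Psi$ be the $\ell^1$ norm and $w=y_1y_2+y_3$, which is calibrated by $(\operatorname{sgn}y_2,\operatorname{sgn}y_1,1,0,\dots,0)$. At a point with $0<y_1,y_2<s/2$, the Wulff condition forces $\zeta_1=\zeta_2=1$, and then fails because $w(y-2se_1-2se_2)>w(y)$. For $w=y_1y_2$, the condition fails on a part of the zero level set with area of order $s$. So the estimate cannot hold level by level.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} does not contain the theorem of \cite{DRNY}. For their integrands they treat every minimizer, obtain a $C^{1,\alpha}$ regular part, and gain a little beyond codimension two. We do not obtain these refinements in our class. Nor do we decide whether the dimension can exceed $n-3$ for elliptic integrands.
\end{remark}

The three theorems follow from the estimate below. Let $F^*$ be the Legendre transform of $F$. For a function $w$ on an open set $U$, call $y\in U$ an \emph{$s$-contact point} if there is $\zeta$ with $F^*(\zeta)<\infty$ such that
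\begin{equation}\label{eq:contact}
-s\big[F^*(\zeta-h/s)-F^*(\zeta)\big]\le w(y+h)-w(y)\le s\big[F^*(\zeta+h/s)-F^*(\zeta)\big]
\end{equation}
whenever $y+h\in U$.

\begin{theorem}\label{thm:contact}
Let $U$ be $B_1\subset\R^N$ or $B_1\cap\{y_N>0\}$. Let $F\ge0$ be convex, coercive and $M$-Lipschitz, with $F(0)=0$, and let $H\in L^\infty(U)$. Suppose that the Lipschitz function $w$ minimizes $\int_UF(\na w)+Hw$ under Lipschitz perturbations compactly supported in $B_1$. Then, for every $s>0$, all points of $U\cap B_{1/2}$ are $s$-contact points, outside a Borel set of measure at most
\[
C(N)\,(M+\|H\|_\infty)^2s^2 .
\]
\end{theorem}

For the Dirichlet energy this is a weak-$L^2$ bound on the Hessian. For a general convex integrand the Hessian is not controlled, but \eqref{eq:contact} still makes sense.

To prove Theorem~\ref{thm:contact}, we slide rescaled copies of $F^*$ until they touch $w$. The contact map is $y\mapsto y-s\sigma(y)$, where $\sigma=DF(\na w)$. Suppose $H=0$. Since $\Div\sigma=0$, the Jacobian of this map is at most one on the contact set. For the same reason, the map preserves the integral of a test function up to an error $O(s^2)$. So at most a volume $O(s^2)$ can fail to be in contact.

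To reach the free boundary, we regard the graphs of the $u_\tau$ as level sets of one function on a half-space. This function minimizes a convex energy with a natural boundary condition, and the coarea formula distributes the estimate among the levels. The passage from flatness to Lipschitz regularity in Theorem~\ref{thm:main}(b) uses a De Giorgi iteration driven by monotone rearrangement.

Several ingredients have precedents. Sliding test functions is the Alexandrov--Bakelman--Pucci method, as used in \cite{S} and, with Wulff shapes, in \cite{CRS}. The estimate is a finite-scale relative of the identity $\Div\Div(\sigma\otimes\sigma)=\operatorname{tr}(D\sigma)^2$ for divergence-free fields. That identity gives Sobolev bounds for $\sigma$ when the ellipticity ratio is bounded \cite{CM,GM}. Lifting to subgraphs is the calibration method of \cite{ABD,BF}. Ordered families of minimizers are the usual setting for generic regularity \cite{HS,FY}, and for monotone rearrangement see \cite{BL}.

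Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:contact} proves Theorem~\ref{thm:contact}. Section~\ref{sec:eps} contains the $\e$-regularity theory and Section~\ref{sec:lift} the lifting. The main theorems are proved in Section~\ref{sec:proofs}, and a Lipschitz estimate is deferred to Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Truncated integrands}
Under (H1) and (H2), $\Phi^*$ is finite, nonnegative and $C^1$, with $\Phi^*(0)=0$. For $M>0$ set
\begin{equation}\label{eq:trunc}
\Phi_M(\xi):=\max_{|\zeta|\le M}\{\zeta\cdot\xi-\Phi^*(\zeta)\}.
\end{equation}
This function is convex and $M$-Lipschitz, and $0\le\Phi_M\le\Phi$. It agrees with $\Phi$ on any given ball once $M$ is large.

\subsection{Geometric properties of minimizers}
An \emph{$L$-Lipschitz minimizer} is a nonnegative $L$-Lipschitz function that minimizes $\E^\Phi$ under compactly supported Lipschitz perturbations. We take $L\ge1$, and constants may depend on $n$, $\Phi$ and $L$. We say that $u$ is \emph{$(\delta,r)$-flat} at $z$ if $|u-h_e(\cdot-z)|\le\delta r$ in $B_r(z)$ for some $e$.

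\begin{lemma}\label{lem:basic}
Assume \textup{(H1)} and \textup{(H2)}.
\begin{enumerate}
\item[(i)] If $u$ is an $L$-Lipschitz minimizer in $B_r(x)$ and $x\in\overline{\{u>0\}}$, then $\sup_{B_r(x)}u\ge c_0r$, with $c_0\in(0,1]$.
\item[(ii)] Locally uniform limits of $L$-Lipschitz minimizers are minimizers. Limits of free boundary points are free boundary points.
\item[(iii)] An entire Lipschitz minimizer $u=f(x\cdot e)$ with $f$ nondecreasing and $0\in\Gamma(u)$ equals $h_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $B_r(x)=B_1$. Put $m(\rho)=|\{u>0\}\cap B_\rho|$ and $S(\rho)=\sup_{B_\rho}u$, and suppose that $S(1)$ is small. For $1/2\le\rho<1$, the competitor $(u-(\rho-|x|)_+)_+$ vanishes in $B_{\rho-S(\rho)}$. Hence
\[
m(\rho-S(\rho))\le C\big[m(\rho)-m(\rho-S(\rho))\big],
\]
so $m(\rho-S(\rho))\le\theta m(\rho)$ with $\theta<1$. Also $S(\rho)^n\le Cm(\rho)$, by the Lipschitz bound. Let $\rho_0=3/4$ and $\rho_{k+1}=\rho_k-S(\rho_k)$. Then $S(\rho_k)\le\min\{S(1),C\theta^{k/n}\}$. If $S(1)$ is small enough, all $\rho_k$ exceed $1/2$, so $m(1/2)=0$. This is a contradiction.

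(ii) A competitor for the limit $u$ can be joined to $u_k$ across a layer of width $\|u_k-u\|_\infty$, at a cost that tends to zero. The energy is lower semicontinuous, so $u$ is a minimizer. The second claim follows from (i).

(iii) Comparison on wide cylinders shows that $f$ minimizes $\int\Phi(f'e)+\chi_{\{f>0\}}$ on $\R$. By strict convexity, $f$ is linear on $(0,\infty)$. Rising from $0$ to height $T$ with slope $t$ costs $T(\Phi(te)+1)/t$, so the slope is $\alpha(e)$.
\end{proof}

\subsection{A counting lemma}
\begin{lemma}\label{lem:count}
Let $d\ge0$ and let $J$ be an interval. Suppose that for almost every $\tau\in J$ and all large $k$, the set $S^\tau_k$ is covered by at most $N_k(\tau)$ balls of radius $2^{1-k}$, where $N_k$ is measurable and $\int_JN_k\le C2^{dk}$. Then, for almost every $\tau$,
\[
\dim_{\Hm}\big(\limsup_kS_k^\tau\big)\le d\qquad\text{and}\qquad\Hm^d\big(\liminf_kS_k^\tau\big)<\infty .
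\]
\end{lemma}

\begin{proof}
For almost every $\tau$, the series $\sum_kN_k(\tau)2^{-(d+1/m)k}$ converges for every $m\in\mathbb N$. This gives the first claim. The second measure is at most $C\liminf_kN_k(\tau)2^{-dk}$, which is finite almost everywhere by Fatou's lemma.
\end{proof}

\section{The contact estimate}\label{sec:contact}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Put $K=M+\|H\|_\infty$. We may assume $Ks\le1/100$, since otherwise the estimate is trivial. The number $s$ is fixed, and $o(1)$ refers to the limit $\e\to0$.

\emph{Step 1: Approximation.} Let $F_\e=F*\rho_\e+\e|\xi|^2$, where $\rho_\e$ is an even mollifier supported in $B_\e$. Then $F_\e$ is smooth and uniformly convex, with bounded Hessian, and
\begin{equation}\label{eq:Fe}
F+\e|\xi|^2\le F_\e\le F+M\e+\e|\xi|^2 .
\end{equation}
Choose smooth $H_\e\to H$ in $L^2$ with $|H_\e|\le\|H\|_\infty$. Let $v=v_\e$ minimize
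\[
\int_UF_\e(\na v)+H_\e v+\tfrac12(v-w)^2
\]
among $H^1$ functions equal to $w$ on $\partial U\cap\partial B_1$. Since $F$ is Lipschitz, $w$ minimizes its own functional in this class. Comparing the two minimality conditions gives
\begin{equation}\label{eq:conv}
\|v-w\|_{L^2}^2+\e\|\na v\|_{L^2}^2\to0 .
\end{equation}
By \eqref{eq:Fe}, the minimum point $\xi_\e$ of $F_\e$ satisfies $|\xi_\e|^2\le M$. Truncating $v$ by the functions $\xi_\e\cdot y\pm k$, with $k$ large, shows that $|v|\le C_0$ independently of $\e$.

By the regularity theory for uniformly elliptic equations and their conormal problems \cite{G,L}, we have $v\in C^2(U)\cap C^1(\overline U\cap B_1)$. Put $\sigma=DF_\e(\na v)$ and $f=H_\e+v-w$. Then
\begin{equation}\label{eq:EL}
\Div\sigma=f\ \text{ in }U,\qquad\sigma_N=0\ \text{ on }\partial U\cap B_1,\qquad|\sigma|\le M+2\e|\na v| .
\end{equation}

\emph{Step 2: The contact map.} For $x\in U\cap B_{3/4}$, maximize
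\[
y\mapsto v(y)-sF_\e^*\big((y-x)/s\big).
\]
By \eqref{eq:Fe}, $F_\e^*(0)\le0$ and $F_\e^*(\zeta)\ge(|\zeta|-M)_+^2/(4\e)-M\e$. Hence the supremum over $U$ is attained at some $y\in\overline U$ with $|y-x|\le Ms+o(1)$. Write $\zeta=(y-x)/s$.

The point $y$ is not on the flat boundary of the half ball. Otherwise $DF_\e^*(\zeta)=\na v(y)+\lambda e_N$ for some $\lambda\ge0$. Convexity would give
\[
\zeta_N=\partial_NF_\e(\na v(y)+\lambda e_N)\ge\sigma_N(y)=0,
\]
whereas $\zeta_N=-x_N/s<0$.

Thus $y\in U$ and $\zeta=\sigma(y)$. In other words, $x=T(y):=y-s\sigma(y)$. The second derivative test gives $sD^2v\le(D^2F_\e(\na v))^{-1}$ at $y$. So the eigenvalues of $DT=I-sD^2F_\e(\na v)D^2v$ are real and nonnegative, and their sum is $N-sf$. By the arithmetic-geometric mean inequality,
\[
0\le\det DT(y)\le(1-sf/N)^N\le e^{-sf}.
\]

Let $\mathcal C_\e^+$ be the set of all these maximum points. Fix $\eta\in C_c^2(B_{3/4})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{5/8}$. Since $T(\mathcal C_\e^+)=U\cap B_{3/4}$, the area formula gives
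\begin{equation}\label{eq:lower}
\int_U\eta\le\int_{\mathcal C_\e^+}\eta(T)\,e^{-sf}.
\end{equation}

\emph{Step 3: Expansion in $s$.} By Taylor's formula,
\[
\int_U\eta(T)e^{-sf}\le\int_U\eta-s\int_U(\sigma\cdot\na\eta+f\eta)+Cs^2\int_U(|\sigma|^2+f^2)e^{s|f|}.
\]
The linear term vanishes by \eqref{eq:EL}. The last integral is at most $CK^2+o(1)$, by \eqref{eq:conv}, \eqref{eq:EL} and the uniform bound on $v$. Subtracting \eqref{eq:lower}, we obtain
\[
\int_{U\setminus\mathcal C_\e^+}\eta(T)e^{-sf}\le CK^2s^2+o(1).
\]
Outside a set of measure $o(1)$ we have $|\sigma|,|f|\le2K$, and then the integrand is at least $1/2$ in $B_{1/2}$. Therefore
\[
|(U\cap B_{1/2})\setminus\mathcal C_\e^+|\le CK^2s^2+o(1).
\]
The same argument for $-v$ and $F_\e(-\,\cdot)$ gives a set $\mathcal C_\e^-$ with the same bound. At $y\in\mathcal C_\e^+\cap\mathcal C_\e^-$, both inequalities in \eqref{eq:contact} hold for $v$ and $F_\e$, with $\zeta=\sigma(y)$.

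\emph{Step 4: Passage to the limit.} Choose a sequence $\e\to0$ along which $v_\e\to w$ almost everywhere. By Fatou's lemma, outside a Borel set of measure $CK^2s^2$, each $y\in U\cap B_{1/2}$ satisfies $v_\e(y)\to w(y)$ and lies in $\mathcal C_\e^+\cap\mathcal C_\e^-$ infinitely often. Along a subsequence depending on $y$, we have $\sigma_\e(y)\to\zeta$.

Comparing the maximum with the value at $x$ gives $sF_\e^*(\sigma_\e(y))\le2C_0$. Since $F_\e\to F$ pointwise,
\[
F^*(\zeta)\le\liminf F_\e^*(\sigma_\e(y))<\infty.
\]
Moreover $F_\e^*\le F^*$, and $F^*$ is continuous on the interior of its domain. This interior is nonempty by coercivity. Hence the upper bound in \eqref{eq:contact} holds for almost every admissible $h$ with $\zeta+h/s$ in the interior. It extends to all admissible $h$, because $w$ is continuous and $F^*$ is continuous along segments in its domain. The lower bound follows in the same way.
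\end{proof}

\section{Epsilon regularity}\label{sec:eps}

This section is needed only for the statements about polynomially convex integrands. We first prove a superlinear inequality for the failure of monotonicity.

\begin{proposition}\label{prop:DG}
Let $u$ be $L$-Lipschitz in $B_2$. Suppose that either
\begin{itemize}
\item $u$ is a minimizer of $\E^G$, where $G$ satisfies \textup{(H1)} and \textup{(H2)}, or
\item $u\ge1$ and $u$ minimizes $\int G(\na u)$.
\end{itemize}
Assume \eqref{eq:poly} on $B_{10L}$. If $|e|=1$, $\gamma>0$ and $1/2\le r<r+\gamma\le1$, then
\begin{equation}\label{eq:DG}
\int_{B_r}(\partial_eu)_-^q\le C\gamma^{-3}|Y|^{1+1/n},\qquad Y:=\{u>0,\ \partial_eu<\gamma\}\cap B_{r+\gamma}.
\end{equation}
The constant depends only on $n$, $L$, $c_0$, the constants in \eqref{eq:poly}, and $\sup_{B_{10L}}|G|$.
\end{proposition}

\begin{proof}
Put $R=r+\gamma/2$. The nondegeneracy of Lemma~\ref{lem:basic}(i) holds in both cases, trivially in the second. We may assume $|Y|>0$.

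\emph{Step 1: Monotonicity at large distances.} Suppose that $x,x+he\in B_R$, $h>0$ and $u(x+he)<u(x)$. Let $\rho=\gamma h/(16L)$. There is a ball $B'\subset B_{2\rho}(x)$ of radius $c\rho$ on which $u\ge c_0\rho/2$.

For almost every $x'\in B'$, the segment $[x',x'+he]$ meets $Y$ in length at least $c_0\rho/(4L)$. Otherwise $u$ would stay positive on the segment, and would increase along it by at least $\gamma h-\rho$. But the increase is at most $4L\rho=\gamma h/4$. By Fubini's theorem, $|Y|\ge c\rho^n$. Consequently
\begin{equation}\label{eq:mono}
u(x+he)\ge u(x)\quad\text{if }x,x+he\in B_R\text{ and }h\ge\ell:=C\gamma^{-1}|Y|^{1/n}.
\end{equation}
The left side of \eqref{eq:DG} is at most $L^q|Y|$. So we may assume $\ell\le c\gamma$ with $c$ small.

Let $\mathcal N$ be the set of $x\in B_R$ such that $u(x+he)<u(x)$ for some $h>0$ with $x+he\in B_R$. Then $\mathcal N\subset\{u>0\}$. By the rising sun lemma, on each line in direction $e$, the increment of $u$ across every component $I$ of $\mathcal N$ is nonpositive. Thus $\gamma|I\setminus Y|\le L|I\cap Y|$ on almost every line, and
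\begin{equation}\label{eq:N}
|\mathcal N|\le C\gamma^{-1}|Y| .
\end{equation}

\emph{Step 2: A competitor.} On $B_{R-\ell}$ define $\check u(x)=\min_{0\le h\le\ell}u(x+he)$. It is $L$-Lipschitz and, by \eqref{eq:mono}, nondecreasing in direction $e$. Also $\check u\le u\le\check u+L\ell$ and $\{\check u<u\}\subset\mathcal N$. Extend $\check u$ to an $L$-Lipschitz function on $\R^n$ that is nondecreasing in direction $e$. One may use the inf-convolution with the support function of $\{|\xi|\le L,\ \xi\cdot e\ge0\}$.

Choose $\varrho\in(r+L\ell,R-2\ell)$ such that the shell $A=B_{\varrho+\ell}\setminus B_{\varrho-L\ell}$ satisfies
\begin{equation}\label{eq:shell}
|\mathcal N\cap A|\le C\ell\gamma^{-1}|\mathcal N| .
\end{equation}
Let $v=\min\{u,\check u+\varrho-|x|\}$ in $B_\varrho$, and $v=\check u$ elsewhere. Then $v=u$ in $B_{\varrho-L\ell}$.

Use coordinates $(y,t)\in e^\perp\times\R e$. Let $v^*(y,\cdot)$ be the nondecreasing rearrangement of $v(y,\cdot)$ on $[-2,2]$. Rearrangement is an $L^\infty$ contraction and does not increase one-dimensional Lipschitz constants. So $v^*$ is $2(L+1)$-Lipschitz. If a line meets $B_\varrho$ in $(t_-,t_+)$, then \eqref{eq:mono} gives
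\[
\check u(y,t_-)\le v(y,t)\le\check u(y,t_++\ell)\qquad\text{for }t\in[t_-,t_++\ell].
\]
Hence $v^*=v$ outside $B_{\varrho+\ell}$, and $z:=v^*+u-v$ is a competitor for $u$.

Let $\mathbf e$ denote the energy density. Almost everywhere on $\{u=v\}\cup\{v^*=v\}$, we have $\mathbf e(z)-\mathbf e(u)=\mathbf e(v^*)-\mathbf e(v)$. Up to a null set, the remaining points lie in $\mathcal N\cap A$. Minimality of $u$ and equimeasurability of $v$ and $v^*$ give
\begin{equation}\label{eq:cost}
\int G(\na v)-G(\na v^*)\le C|\mathcal N\cap A| .
\end{equation}

\emph{Step 3: The gain from rearrangement.} For $\varphi\in C^1(\R)$, differentiate the identity $\int\varphi(v^*)\,dt=\int\varphi(v)\,dt$ in $y$. Use also that $v^*=v$ at $t=\pm2$. We find that for almost every $y$ and every bounded Borel function $\psi$,
\begin{equation}\label{eq:cond}
\int\psi(v^*)\na v^*\,dt=\int\psi(v)\na v\,dt .
\end{equation}

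The gradient of $v^*(y,t)-v^*(y,t')$ vanishes almost everywhere on its zero set. Thus, for almost every $y$, $\na v^*$ is constant on each interval where $v^*(y,\cdot)$ is constant. Since $v^*(y,\cdot)$ is monotone, it follows that $\na v^*=\Xi(v^*)$ almost everywhere on the line. Here $\Xi$ is a Borel function with $|\Xi|\le2(L+1)$ and $\Xi\cdot e\ge0$.

Apply \eqref{eq:poly} with $\xi=\Xi(v)$, $\xi'=\na v$ and a Borel choice of subgradient. The linear term integrates to zero, by \eqref{eq:cond} and equimeasurability. Therefore
\[
\int G(\na v)-G(\na v^*)\,dt\ge c\int|\na v-\Xi(v)|^q\,dt\ge c\int(\partial_ev)_-^q\,dt .
\]
Integrate in $y$ and combine with \eqref{eq:N}, \eqref{eq:shell} and \eqref{eq:cost}.
\end{proof}

\begin{proposition}\label{prop:int}
Let $G$ be polynomially convex, and let $L\ge1$ and $\delta\in(0,1)$. There is $\e>0$ with the following property. If $w$ is an $L$-Lipschitz minimizer of $\int G(\na w)$ in $B_2$ and $|w-a\cdot x-b|\le\e$ there, with $|a|\le L$, then $|\na w-a|\le\delta$ almost everywhere in $B_{1/2}$.
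\end{proposition}

\begin{proof}
Translating $G$ and subtracting an affine function from it, we may take $a=0$, $b=0$ and $G\ge G(0)=0$. Cutting $w$ off in a shell of width $\e$ gives $\int_{B_1}|\na w|^q\le C\e$.

Fix $e$. For $k\ge1$ put
\[
\kappa_k=\delta(1-2^{-k}),\qquad r_k=\tfrac12+2^{-k},\qquad Y_k=|\{\partial_ew<-\kappa_k\}\cap B_{r_k}|.
\]
Apply Proposition~\ref{prop:DG} with $\gamma=\delta2^{-k-2}$ to $w+(\kappa_k+\gamma)x\cdot e+10$, translating $G$ accordingly. This gives $Y_{k+1}\le C^kY_k^{1+1/n}$. Since $Y_1\le C\e$, we have $Y_k\to0$ when $\e$ is small. Thus $\partial_ew\ge-\delta$ in $B_{1/2}$ for every $e$.
\end{proof}

\begin{theorem}\label{thm:eps}
Let $\Phi$ satisfy \textup{(H1)} and \textup{(H2)} and be polynomially convex. For every $L\geq1$ and $\delta>0$ there is $\e>0$ with the following property. If $u$ is an $L$-Lipschitz minimizer in $B_2$ and $|u-h_\nu|\le\e$ there, then
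\[
|\na u-\alpha(\nu)\nu|\le\delta\qquad\text{a.e. in }\{u>0\}\cap B_{1/2}.
\]
In particular, if $\delta$ is small, $\Gamma(u)\cap B_{1/4}$ is a Lipschitz graph.
\end{theorem}

\begin{proof}
The function $\alpha$ is continuous and positive. Put $a=\alpha(\nu)\nu$ and assume $\delta<\frac12\min\alpha$. Define
\[
V=\{u>0,\ |\na u-a|>\delta\},\qquad A(\theta,B)=\int_{\{|e|=1,\ e\cdot\nu>\theta\}}\int_B(\partial_eu)_-^q\,dx\,de .
\]

\emph{Step 1: A local criterion.} There are $\theta,\e_0\in(0,1/8)$ and $R_0>1$, independent of $\nu$ and $u$, with the following property. If $u(x)>0$, $d=\dist(x,\Gamma(u))$, $B_{R_0d}(x)\subset B_2$ and $A(\theta,B_{R_0d}(x))\le\e_0d^n$, then $|V\cap B_{d/8}(x)|=0$.

Suppose not, and rescale counterexamples to $x=0$ and $d=1$, with $\theta,\e_0\to0$ and $R_0\to\infty$. A subsequence converges to an entire minimizer that is nondecreasing in every direction $e$ with $e\cdot\nu>0$. It is therefore a function of $x\cdot\nu$. By Lemma~\ref{lem:basic}, it is a translate of $h_\nu$ that is affine in $B_1$. Proposition~\ref{prop:int} gives a contradiction.

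\emph{Step 2: Iteration.} For $k\ge1$ put $\theta_k=\theta(1-2^{-k})$, $r_k=\frac12+2^{-k}$ and $A_k=A(\theta_k,B_{r_k})$. The sequence $A_k$ is nonincreasing.

By nondegeneracy and Proposition~\ref{prop:int}, as $\e\to0$ the gradient $\na u$ converges uniformly to $\na h_\nu$ on compact subsets of $B_2\setminus\nu^\perp$. Thus $A_1\to0$. Also, for small $\e$, almost every point of $V\cap B_1$ has $R_0d\le1/8$.

Let $\beta>0$ be small, and choose $\e$ so that $A_1\le\beta^{2n}$. We prove by induction that $A_k\le\beta^k$. This holds for $k\le2n$. Suppose that it holds up to some $k\ge2n$.

Let $x$ be a density point of $V$ in $B_k':=B_{r_k-2^{-k-2}}$. Let $j\le k$ be the largest index with $R_0d\le2^{-j-2}$. Then $B_{R_0d}(x)\subset B_{r_j}$, and Step 1 gives $A(\theta_j,B_{R_0d}(x))>\e_0d^n$. If $j<k$, then $d>2^{-j-3}/R_0$, which contradicts $A_j\le\beta^j$ for small $\beta$. Hence $j=k$, and Vitali's covering lemma yields
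\begin{equation}\label{eq:V}
|V\cap B_k'|\le CA_k .
\end{equation}

Now let $e\cdot\nu>\theta_{k+1}$ and $\gamma=c2^{-k}$, with $c$ small. At points of $\{u>0\}\setminus V$ we have $\partial_\nu u\ge|a|/2$. If $\partial_eu<\gamma$ at such a point, tilt $e$ by subtracting $\theta2^{-k-3}\nu$. This shows that $\partial_{e'}u\le-c2^{-k}$ for all $e'$ in a cap of radius comparable to $2^{-k}$ inside $\{e'\cdot\nu>\theta_k\}$. Together with \eqref{eq:V}, this gives
\[
|\{u>0,\ \partial_eu<\gamma\}\cap B_{r_{k+1}+\gamma}|\le C^kA_k .
\]
Apply Proposition~\ref{prop:DG} and integrate in $e$. We obtain $A_{k+1}\le C^kA_k^{1+1/n}$, with $C$ independent of $\beta$. For small $\beta$ and $k\ge2n$, this is at most $\beta^{k+1}$.

By \eqref{eq:V}, $|V\cap B_{1/2}|=0$. In particular $u$ is monotone in a cone of directions around $\nu$, which gives the last assertion.
\end{proof}

\section{The convex lifting}\label{sec:lift}

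Here $\Phi$ satisfies (H1) and (H2), and $D$ and $g$ are as in Theorem~\ref{thm:main}. The next estimate is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:lip}
There are $L$ and $M_0$ such that, for all $\tau>0$, $M\ge M_0$ and $\e\in(0,1]$, every minimizer of $\E^{(1-\e)\Phi_M+\e\Phi}$ with boundary values $g+\tau$ is $L$-Lipschitz.
\end{proposition}

Taking $\e=1$, the minimizers of $\E^\Phi$ form a compact subset of $C(\overline D)$. This set is closed under maxima, since
\begin{equation}\label{eq:lattice}
\E^\Phi(u\vee v)+\E^\Phi(u\wedge v)=\E^\Phi(u)+\E^\Phi(v).
\end{equation}
So the largest minimizer $u_\tau$ exists.

Fix $M\ge M_0$ so large that $\partial\Phi(B_{2L})\subset B_{M/2}$. Then $\Phi_M=\Phi$ on $B_{2L}$, so the minimum energy in Proposition~\ref{prop:lip} is at least $\E^\Phi(u_\tau)$. Letting $\e\to0$ gives
\begin{equation}\label{eq:relax}
\E^{\Phi_M}(v)\ge\E^\Phi(u_\tau)\qquad\text{for every Lipschitz }v\ge0\text{ with boundary values }g+\tau .
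\end{equation}

Fix $J=[\tau_0,\tau_1]$ with $0<\tau_0<\tau_1\le2\tau_0$. For $\tau\in J$, the free boundary $\Gamma(u_\tau)$ has distance at least $\tau_0/L$ from $\partial D$. On $D\times(0,\infty)$ define
\[
w(x,t):=\inf\{\tau\in J:\ u_\tau(x)\ge t\},
\]
with $w=\tau_1$ if the set is empty.

\begin{lemma}\label{lem:w}
The function $w$ is Lipschitz. For $\tau\in(\tau_0,\tau_1)$ it equals $\tau$ on the graph of $u_\tau$ over $\{u_\tau>0\}$, and
\begin{equation}\label{eq:levels}
\{w<\tau\}\subset\{t\le u_\tau(x)\}\subset\{w\le\tau\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau'<\tau$ be in $J$ and let $|h|\le(\tau-\tau')/L$. The inequality
\begin{equation}\label{eq:hor}
u_{\tau'}(x+h)\le u_\tau(x)
\end{equation}
holds on the boundary of $D\cap(D-h)$. By \eqref{eq:lattice} and the maximality of $u_\tau$, it holds inside.

By \eqref{eq:hor} and nondegeneracy, $u_\tau\ge c(\tau-\tau')$ on $\Gamma(u_{\tau'})$. In $\{u_{\tau'}>0\}$ both functions minimize the strictly convex functional $\int\Phi(\na u)$. The comparison principle gives
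\[
u_\tau\ge u_{\tau'}+c(\tau-\tau')\qquad\text{in }\{u_{\tau'}>0\}.
\]
This inequality and \eqref{eq:hor} imply all the assertions.
\end{proof}

Put $K_0=1+\max_{\overline B_M}\Phi^*$ and
\[
W_0=\{(-\zeta,\theta):\ |\zeta|\le M,\ -K_0\le\theta\le-\Phi^*(\zeta)\},\qquad W=W_0+[0,1]e_{n+1}.
\]
Let $\Psi_0$ and $\Psi$ be the support functions of these convex bodies. The origin is interior to $W$, and
\[
\Psi(\nu)=\Psi_0(\nu)+(\nu_{n+1})_+,\qquad\Psi(-\xi,1)=\Phi_M(\xi)+1 .
\]

\begin{lemma}\label{lem:lift}
The function $w$ minimizes $\int_{D\times(0,\infty)}\Psi(\na w)$ under Lipschitz perturbations with compact support in $D\times[0,\infty)$.
\end{lemma}

\begin{proof}
For $E\subset D\times(0,\infty)$ let $P(E)$ be the integral of $\Psi(\nu)$ over $\partial^*E\cap(D\times(0,\infty))$, where $\nu$ is the outer normal. By \eqref{eq:levels}, $P(\{w<\tau\})=\E^\Phi(u_\tau)$ for almost every $\tau\in J$. Let $\tilde w$ be a competitor. By the coarea formula, it suffices to prove $P(E)\ge\E^\Phi(u_\tau)$ for $E=\{\tilde w<\tau\}$ and almost every $\tau\in J$.

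Let $v(x)$ be the length of the vertical section of $E$ over $x$. Then $v\in BV(D)$, and $v=u_\tau$ near $\partial D$. Almost every section of positive length has an upper endpoint, so
\[
\int_{\partial^*E}(\nu_{n+1})_+\ge|\{v>0\}|.
\]
For $\zeta\in C_c^1(D;\overline B_M)$, the field $(-\zeta(x),-\Phi^*(\zeta(x)))$ takes values in $W_0$. The divergence theorem and $\Phi^*\ge0$ give
\[
\int_{\partial^*E\cap\{t>0\}}\Psi_0(\nu)\ge-\int_Dv\Div\zeta-\int_D\Phi^*(\zeta).
\]
The supremum of the right side over $\zeta$ is the relaxed integral $\int_D\Phi_M(Dv)$. Thus
\[
P(E)\ge\int_D\Phi_M(Dv)+|\{v>0\}|.
\]

Mollifying $v$ away from $\partial D$ gives Lipschitz functions $v_k\to v$ in $L^1$, with the same boundary values, such that $\limsup\int\Phi_M(\na v_k)\le\int\Phi_M(Dv)$. Let $\eta\in C_c^1(D;[0,1])$ equal one on $\{v=0\}$. Apply \eqref{eq:relax} to $(v_k-\delta\eta)_+$. Letting $k\to\infty$ and then $\delta\to0$ proves the claim.
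\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We apply Theorem~\ref{thm:contact} after rescaling, in finitely many balls or half balls covering the compact set under consideration. We write $\mathcal B_s$ for the union of the exceptional sets, so that $|\mathcal B_s|\le Cs^2$ for small $s$.

If $F$ is the support function of $W$, then $F^*$ is zero on $W$ and infinite elsewhere. In that case \eqref{eq:contact} says that, within $U$,
\begin{equation}\label{eq:wulff}
w\le w(y)\ \text{ on }y+s(W-X),\qquad w\ge w(y)\ \text{ on }y-s(W-X),
\end{equation}
for some $X\in W$. In addition, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_\R\Hm^{N-1}(\{w=\tau\}\cap\mathcal B_s)\,d\tau=\int_{\mathcal B_s}|\na w|\le Cs^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to consider $\tau\in J$, with $J$ as in Section~\ref{sec:lift}. We discard the endpoints and the countably many $\tau$ with $|\{w=\tau\}|>0$, and write $u=u_\tau$. By Lemmas~\ref{lem:w} and \ref{lem:lift}, Theorem~\ref{thm:contact} applies to $w$ in half balls centered on $D\times\{0\}$. We use finitely many of them to cover a neighborhood of $\{\dist(\cdot,\partial D)\ge\tau_0/L\}\times\{0\}$.

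\emph{Step 1: Contact points on a graph.} Let $y=(x,t)\notin\mathcal B_s$ lie in this neighborhood, with $t=u(x)>0$. By \eqref{eq:levels} and \eqref{eq:wulff}, within the upper half-space, the set $y+s(W-X)$ lies below the graph of $u$ and $y-s(W-X)$ lies above it.

Since $u$ is $L$-Lipschitz, $W-X$ is disjoint from the open cone $\{(h,k):k>L|h|\}$. Hence $W$ has an outer normal $(-a,1)$ at $X$, with $|a|\le L$. It follows that $X=(-\zeta,1-\Phi^*(\zeta))$, where $\zeta\in\partial\Phi(a)$. In particular $|\zeta|<M/2$ and $D\Phi^*(\zeta)=a$. For $|h|\le Ms/2$, the two inclusions give
\[
t-s\big[\Phi^*(\zeta-h/s)-\Phi^*(\zeta)\big]\le u(x+h)\le\Big(t+s\big[\Phi^*(\zeta+h/s)-\Phi^*(\zeta)\big]\Big)_+ .
\]
If $\omega$ is the modulus of continuity of $D\Phi^*$ on $\overline B_M$, then
\begin{equation}\label{eq:flat}
|u(x+h)-(t+a\cdot h)_+|\le|h|\,\omega(|h|/s).
\end{equation}

\emph{Step 2: Flatness.} Given $\delta>0$, there is $K=K(\delta)$ such that the following holds for small $r$. If $z\in\Gamma(u)$ and some $x\in B_r(z)\cap\{u>0\}$ satisfies $(x,u(x))\notin\mathcal B_{Kr}$, then $u$ is $(\delta,r)$-flat at $z$.

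Otherwise, take counterexamples with $K\to\infty$ and $Kr\to0$, and rescale them at $z$ by the factor $r$. By \eqref{eq:flat} and Lemma~\ref{lem:basic}(ii), a subsequence converges to an entire minimizer that is the positive part of an affine function and has $0$ on its free boundary. By Lemma~\ref{lem:basic}(iii), the limit is a half-plane solution. This is a contradiction.

\emph{Step 3: Counting.} Let $S_k^\tau(\delta)$ be the set of $z\in\Gamma(u_\tau)$ at which $u_\tau$ is not $(\delta,r)$-flat, where $r=2^{-k}$. For such $z$, the whole graph over $B_r(z)\cap\{u_\tau>0\}$ lies in $\{w=\tau\}\cap\mathcal B_{Kr}$. By nondegeneracy, its area is at least $cr^n$. Taking a maximal disjoint family of these balls, we cover $S_k^\tau(\delta)$ by at most
\[
N_k(\tau):=Cr^{-n}\Hm^n(\{w=\tau\}\cap\mathcal B_{Kr})
\]
balls of radius $2r$. By \eqref{eq:coarea}, $\int_JN_k\le C_\delta\,2^{(n-2)k}$. So Lemma~\ref{lem:count} applies with $d=n-2$, for each $\delta=1/m$.

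Every free boundary point outside $\bigcup_m\limsup_kS_k^\tau(1/m)$ is flat. This proves (a).

For (b), Theorem~\ref{thm:eps} shows that $\Sing(u_\tau)\subset\liminf_kS_k^\tau(1/m)$ for a fixed large $m$. Thus its $\Hm^{n-2}$ measure is finite. At a point outside $\bigcup_m\liminf_kS_k^\tau(1/m)$, Theorem~\ref{thm:eps} applies at some scale for every $\delta$. Hence $\na u_\tau|_{\{u_\tau>0\}}$ has an essential limit there, of length at least $\min\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Suppose $|\{w=\tau\}|=0$. If $y\in M_\tau\subset\{w=\tau\}$ satisfies \eqref{eq:wulff}, then $X\in\partial W$ and the Wulff condition holds at $y$. Together with \eqref{eq:coarea}, this proves (a).

For (b), recall that almost every $E_\tau$ locally minimizes $\int_{\partial^*E}\Psi(\nu)+\int_EH$, where $\nu$ is the inner normal. Such sets satisfy
\[
\Hm^{N-1}(M_\tau\cap B_r(z))\ge cr^{N-1}\qquad\text{for }z\in M_\tau\text{ and small }r,
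\]
with no ellipticity assumption; see \cite{ANP,CGN}.

Strict convexity of $\{\Psi\le1\}$ means that $\partial W$ is $C^1$. So for each $\delta$ there is $K(\delta)$ with the following property. If $M_\tau\cap B_{\delta r/4}(z)$ contains a point outside $\mathcal B_{Kr}$, then in $B_r(z)$ the set $E_\tau$ lies between two parallel half-spaces whose boundaries are at distance $\delta r$ from $z$.

Each point where this conclusion fails therefore accounts for area $c_\delta r^{N-1}$ in $\{w=\tau\}\cap\mathcal B_{Kr}$. By \eqref{eq:coarea}, Lemma~\ref{lem:count} applies with $d=N-3$. We conclude as in Step 3 above, exhausting $\Omega$ by compact sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Subtract an affine function so that $F\ge F(0)=0$. Then $F$ is coercive. Let $L\geq1$ be a Lipschitz constant of $w$. Replace $F$ by a truncation as in \eqref{eq:trunc} that agrees with it on $B_{L+2}$. By convexity, $w$ remains a minimizer.

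At an $s$-contact point $y$, \eqref{eq:contact} gives $F^*(\zeta+k)-F^*(\zeta)\ge-L|k|$ for small $k$, and hence for all $k$. So $\zeta\in\partial F(a)$ for some $|a|\le L$. Now
\[
F^*(\zeta+k)-F^*(\zeta)-a\cdot k=\sup_\xi\big\{k\cdot(\xi-a)-[F(\xi)-F(a)-\zeta\cdot(\xi-a)]\big\}.
\]
By strict convexity and compactness, the right side is $o(|k|)$ as $k\to0$, uniformly in $a$ and $\zeta$. Thus
\[
|w(y+h)-w(y)-a\cdot h|\le|h|\,\omega(|h|/s)
\]
for small $|h|/s$, with a fixed modulus $\omega$.

Suppose that in $B_r(z)$ the function $w$ is not within $\delta r$ of an affine function of slope at most $L$. Then $B_r(z)\subset\mathcal B_{Kr}$, with $K=K(\delta)$. Locally, these points $z$ are covered by $C_\delta r^{2-N}$ balls of radius $2r$. Apply Lemma~\ref{lem:count} with $d=N-2$ and no dependence on $\tau$. Its first conclusion gives the statement on blow-ups. Its second conclusion and Proposition~\ref{prop:int} give the statement on continuity.
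\end{proof}

\appendix
\section{Proof of the Lipschitz estimate}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
Let $G=(1-\e)\Phi_M+\e\Phi$. This function is strictly convex and has $p$-growth. Minimizers $v\ge0$ therefore exist in $W^{1,p}(D)$ and are continuous in $D$ \cite[Chapter 7]{G}. We need a bound that is uniform in $\e$ and $M$. We use that $G\le\Phi$, with equality on a ball that is as large as we wish when $M$ is large.

\emph{Step 1: Barriers.} Fix $x_b\in\partial D$. Let $P^\pm$ be affine functions touching $g+\tau$ from above and below at $x_b$. Since $D$ is convex, we may steepen $P^-$ by a bounded amount so that its slope $a$ satisfies $\zeta\cdot a-\Phi(a)>1$ for $\zeta\in\partial\Phi(a)$. Then, almost everywhere,
\[
G(\na v)+\chi_{\{v>0\}}\ge G(a)+1+\zeta\cdot(\na v-a),
\]
with equality only where $\na v=a$. Comparison with $v\vee P^-$ gives $v\ge P^-$. Since $P^+>0$ in $D$, comparison with $v\wedge P^+$ gives $v\le P^+$. Hence
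\begin{equation}\label{eq:bdry}
|v(x)-v(x_b)|\le L_1|x-x_b|\qquad\text{for }x\in\overline D,\ x_b\in\partial D .
\end{equation}

\emph{Step 2: Linear growth.} Suppose that $Z=\{v=0\}$ is nonempty. We claim that $v\le\Theta\dist(\cdot,Z)$ for a large constant $\Theta$.

Otherwise $v-\Theta\dist(\cdot,Z)$ has a positive maximum at some $x_0$. Put $\rho=v(x_0)/\Theta$. Then $\dist(x_0,Z)<\rho$ and $v(x)\le\Theta(\rho+|x-x_0|)$. By \eqref{eq:bdry}, $B_{8\rho}(x_0)\subset D$ if $\Theta>17L_1$. The function $\hat v(x)=v(x_0+\rho x)/(\Theta\rho)$ satisfies $0\le\hat v\le9$ in $B_8$ and $\hat v(0)=1$, and it has a zero in $B_1$.

Let $\hat G(\xi)=\Theta^{-p}G(\Theta\xi)$. Suppose $G=\Phi$ on $\overline B_{R\Theta}$, and let $C/\Theta\le K\le R$. By convexity and (H2), $\hat G(\xi)\ge cK^{p-1}|\xi|$ for $|\xi|\ge K$. Let $\psi$ be Lipschitz, and let $A\Subset B_8$ be either $\{\hat v>\psi\}$ with $\psi\ge0$, or $\{\hat v<\psi\}$. Comparison with $\psi$ on $A$ gives, for every measurable $A'\subset A$,
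\begin{equation}\label{eq:cacc}
\int_{A'}|\na\hat v|\le K|A'|+CK^{1-p}\big(\|\na\psi\|_\infty+\Theta^{-1}\big)^p|A| .
\end{equation}

We first derive De Giorgi's lemma. There is $\mu>0$, depending only on $n$, $p$ and $\Lambda$, such that for $k\ge0$, $C/\Theta\le h\le9\le R$ and $\varrho\in\{1,2\}$,
\begin{equation}\label{eq:dg}
\left.\begin{array}{l}(\hat v-k)_\pm\le h\text{ in }B_{2\varrho}\\ |\{(\hat v-k)_\pm>0\}\cap B_{2\varrho}|\le\mu\end{array}\right\}\ \Longrightarrow\ (\hat v-k)_\pm\le h/20\text{ in }B_\varrho .
\end{equation}
Indeed, take $k_j=k\pm(1-2^{-j})h/20$ and $\varrho_j=\varrho(1+2^{-j})$. Use \eqref{eq:cacc} with $K=h$ and $\psi=k_j\pm C2^jh(|x|-\varrho_{j+1})_+$. The Sobolev inequality in $W^{1,1}$ then gives $Y_{j+1}\le C^{j+1}Y_j^{1+1/n}$ for $Y_j=|\{(\hat v-k_j)_\pm>0\}\cap B_{\varrho_j}|$, and \eqref{eq:dg} follows.

Since $\hat v(0)=1$, \eqref{eq:dg} with $k=1/2$ and $h=9$ shows that $|\{\hat v>1/2\}\cap B_2|>\mu$. Let $h_j=2^{-j}$ and $\Delta_j=\{h_{j+1}<\hat v<h_j\}\cap B_4$ for $1\le j\le m$. Use \eqref{eq:cacc} with $\psi=h_j\min\{1,(7-|x|)/3\}$, $A'=\Delta_j$ and $K=\kappa h_j$. De Giorgi's isoperimetric inequality gives
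\[
\mu\,|\{\hat v\le h_{j+1}\}\cap B_4|\le Ch_j^{-1}\int_{\Delta_j}|\na\hat v|\le C\big(\kappa|\Delta_j|+\kappa^{1-p}\big).
\]
For some $j\le m$ we have $|\Delta_j|\le|B_4|/m$. Choose $\kappa$ large and then $m$ large, so that $|\{\hat v\le h_{j+1}\}\cap B_4|\le\mu$ for this $j$. Then \eqref{eq:dg} with $k=h=h_{j+1}$ gives $\hat v>0$ in $B_2$, a contradiction. The argument requires only $\Theta\ge C2^m$, $\Theta>17L_1$ and $R\ge\max\{\kappa,9\}$. These conditions fix $\Theta$, and then $M_0$.

\emph{Step 3: Translations.} Let $L>\max\{\Theta,L_1\}$ and $h\ne0$. Put
\[
V=\{x\in D\cap(D-h):\ v(x+h)>v(x)+L|h|\}.
\]
By Steps 1 and 2, both $V$ and $V+h$ are compactly contained in $\{v>0\}\cap D$. So $v$ and $v(\cdot+h)-L|h|$ minimize the strictly convex functional $\int_VG(\na\,\cdot\,)$ with the same boundary values. They must coincide on $V$, and hence $V$ is empty.
\end{proof}

\end{document}
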